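\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib,algorithm,algorithmic,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\T}{^{\top}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{\bf One-Round Distributed Principal Component Analysis: The Exact Price of Statistical Efficiency in Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
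When each machine holds about as many observations as there are variables, divide-and-conquer principal component analysis (PCA) is less accurate than PCA on the pooled data. We determine how much of this loss is forced by a single round of communication. In the Gaussian spiked model of dimension $p$, we find the minimax risk, with its exact constant, over all one-round protocols with $p\ll B\lesssim p^2$ bits per machine, whenever there are enough machines for consistency. With $\beta$ bits per covariance entry, the optimal efficiency is the value of a variational problem from random matrix theory, and it is less than one for every finite $\beta$. For one machine reporting to another, we find the exact risk and a sharp phase transition that moves from the local to the pooled threshold as $\beta$ grows. Both results rest on a linearization theorem: for estimating the spike, an arbitrary message acts like a matrix, the conditional mean of a local resolvent.
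\end{abstract}

\section{Introduction}

Principal component analysis (PCA) summarizes a data set by the leading eigenvectors of its sample covariance matrix. When the observations are held by many machines, this matrix is costly to assemble, and one must decide what each machine should report. The standard answer, due to \citet{fan2019}, is to report the local leading eigenvectors and average the corresponding projectors. This takes one round of communication. Other aggregation rules and iterative methods appear in \citet{garber2017}, \citet{chari2021} and \citet{chen2022}.

\citet{li2025} examined this estimator when the local sample size $n$ is proportional to the dimension $p$, and identified two gaps between it and pooling PCA. Above the local phase transition, its variance is larger by an explicit constant factor. Below that transition, the local eigenvectors are asymptotically orthogonal to the signal, although pooling PCA may still work. Their remedy is to add rounds of communication. For a fixed number of data matrices, \citet{baharav2025} give a related exact comparison.

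These results concern particular estimators. They leave open whether the two gaps are intrinsic to one round, and how far longer messages can close them. General lower bounds for distributed estimation \citep{duchi2014,braverman2016,barnes2020,dudeja2024,rahmani2025} address orders of magnitude, so they cannot resolve a constant-factor gap. Exact trade-offs between bits and accuracy are known for the Gaussian CEO problem \citep{oohama1998} and for products of Gaussian matrices \citep{op2024}, where the source has independent coordinates. In PCA the object to be compressed turns out to be the resolvent of a Wishart matrix. We are not aware of an earlier exact trade-off for this problem.

\subsection{Problem Formulation}

Machine $k\in\{1,\dots,K\}$ holds $n$ observations, the rows of $X_k\in\mathbb R^{n\times p}$.

\begin{assumption}[Gaussian spiked model]\label{as}
The observations are independent $N(0,\Sigma)$ vectors with $\Sigma=I+l\,uu\T$, where $u$ is an unknown unit vector. The spike $l>0$ is fixed and known, $p/n\to c\in(0,\infty)$, and $l\ne\sqrt c$.
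\end{assumption}

In a \emph{one-round protocol with budget $B$}, all parties see a public random variable $\omega$ independent of the data. Machine $k$ computes a message $M_k\in\{0,1\}^B$ from $X_k$, $\omega$ and private randomness. The center then computes a unit vector $\hat u$ from $(\omega,M_1,\dots,M_K)$. The maps are arbitrary and may differ between machines. The minimax risk is
\[
R(K,B)=\inf_{\text{protocols}}\ \sup_u\ \E\|\hat u\hat u\T-uu\T\|_F^2 .
\]
Both $K$ and $B$ may depend on $p$. We assume throughout that
\begin{equation}\label{budget}
B/p\to\infty,\qquad 2B/p^2\to\beta\in[0,\infty),
\end{equation}
so $\beta$ is the number of bits per distinct covariance entry. For large $K$, pooling PCA has asymptotic risk $2/(K\vartheta)$ \citep[Lemma 1]{li2025}, where
\[
\vartheta=\frac{l^2}{c(1+l)} .
\]
The \emph{efficiency} of a protocol is this quantity divided by its risk.

\subsection{Main Contributions and Notations}

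Theorem \ref{thm:many} settles the efficiency gap. It determines $R(K,B)$ up to a factor $1+o(1)$, on both sides of the local threshold, whenever this risk tends to zero. In particular, no finite number of bits per entry gives full efficiency. By contrast, two rounds of $O(p)$ real numbers do so above the local threshold \citep[Theorem 2]{li2025}.

Theorem \ref{thm:two} treats the phase transition gap, for one machine reporting to a center that has its own sample. It gives the limiting minimax risk for every $\beta$, and hence the exact condition under which an informative estimator exists.

The main difficulty is that a message can be any function of the data, so the posterior of $u$ given the message has no evident structure. Theorem \ref{thm:lin} shows that after a negligible amount of information is added, its score is linear in $u$. Both problems then reduce to counting the orthonormal bases that nearly diagonalize a given matrix.

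We write $\|\cdot\|$ for the Euclidean norm, and $\|\cdot\|_2$, $\|\cdot\|_F$ for the operator and Frobenius norms. Put $\tau(A)=\tr(A)/p$ and $P_u=I-uu\T$. Logarithms are natural and limits are as $p\to\infty$. Constants $C$, and those implicit in $\lesssim$, do not depend on $p$, $K$, $B$ or the protocol.

\section{Methodology}

For a machine with data $X$, let $S=X\T X/n$. The likelihood of $u$ is proportional to $\exp(-p\,u\T Hu/2)$, where
\begin{equation}\label{H}
H=\Big(1+\frac{nl}p\Big)I-\frac{nl}{p(1+l)}\,S .
\end{equation}
Let $h(\lambda)=1+l/c-l\lambda/\{c(1+l)\}$. On the support of the Marchenko--Pastur law with ratio $c$ we have $h\ge2a_-$, where $a_-=(l-\sqrt c)^2/\{2c(1+l)\}$. Define the \emph{local resolvent}
\[
G=\max(H,a_-)^{-1},
\]
with the maximum applied to the eigenvalues. Its limiting spectral distribution $\mu$ is the law of $1/h(\lambda)$ when $\lambda$ follows the Marchenko--Pastur law, including the atom at zero if $c>1$.

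\begin{algorithm}[h]
\caption{One-round PCA by resolvent coding.}\label{alg}
\begin{algorithmic}[1]
\REQUIRE A positive diagonal matrix $A_0$. Put $B_1=\lfloor\sqrt{Bp}\rfloor$ if $l>\sqrt c$, and $B_1=0$ otherwise. Each machine has its own public codebook of $2^{B-B_1}$ Haar orthogonal matrices and $2^{B_1}$ uniform unit vectors, all independent.
\STATE Machine $k$ sends the index of the matrix $O_k$ that minimizes $\tr(OA_0^2O\T G_k)$.
\STATE If $l>\sqrt c$, it also sends the index of the vector $\hat v_k$ closest, up to sign, to its leading eigenvector, and $\hat P_k=I-\hat v_k\hat v_k\T$. Otherwise $\hat P_k=I$.
\STATE The center forms $A_k=\hat P_kO_kA_0O_k\T\hat P_k$.
\RETURN The eigenvector of $\sum_kA_k$ with the smallest eigenvalue.
\end{algorithmic}
\end{algorithm}

Algorithm \ref{alg} lies between two familiar procedures. If $A_0$ is a multiple of $I$ and $l>\sqrt c$, it is a quantized version of the estimator of \citet{fan2019}. If each $A_k$ equaled $H_k$, it would be pooling PCA. When $G=H^{-1}$, Step 1 picks the codeword $A=OA_0O\T$ that minimizes $\tr\{(A-H)G(A-H)\}$. The covariance matrix is therefore quantized most finely in the directions where the spike is most likely to lie. The best $A_0$ is given in Theorem \ref{thm:many}.

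\section{Theory}

For a Haar orthogonal $O$, the diagonal entries of $O\T GO$ concentrate at $\bar x=\int x\,d\mu$. A long message lets a machine name an atypical basis, in which they are spread out. \citet{bgh2022} proved that their empirical distribution is close to a given law $\nu$ with probability about $2^{-\cD(\nu)p^2/2}$, where
\begin{equation}\label{D}
\cD(\nu)=\frac2{\log2}\,\sup_\sigma\Big\{\frac12\int_0^1T_\sigma(t)T_\nu(t)\,dt-\mathcal I(\sigma,\mu)\Big\}.
\end{equation}
Here $\sigma$ ranges over laws with a finite first moment and $T_\sigma$ is the quantile function. The functional $\mathcal I$ is the limiting spherical integral of \citet{gz2002},
\[
\mathcal I(\sigma,\mu)=\lim p^{-2}\log\int\exp\Big\{\frac p2\tr(YOY'O\T)\Big\}\,dO,
\]
where the spectral distributions of $Y$ and $Y'$ tend to $\sigma$ and $\mu$. For its numerical evaluation see \citet{mm2026}. The diagonal laws reachable with $\beta$ bits per entry form the compact set
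\[
\cN_\beta=\{\nu:\cD(\nu)\le\beta\}.
\]
Table \ref{tab} summarizes the resulting efficiencies.

\begin{table}[h]
\centering
\caption{Optimal one-round efficiency with many machines; $\kappa$ is defined in \eqref{kappa}.}\label{tab}
\smallskip
\begin{tabular}{ccc}
\toprule
Bits per machine & $l<\sqrt c$ & $l>\sqrt c$\\
\midrule
$p\ll B\ll p^2$ & $\kappa B\log2/(\vartheta p^2)$ & $1-c/l^2$\\[3pt]
$B\sim\beta p^2/2$ & \multicolumn{2}{c}{$\vartheta^{-1}\{\max_{\nu\in\cN_\beta}\int x^{-1}d\nu-1\}$}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Linearization of Arbitrary Messages}

Let $u$ be uniform on the sphere and consider one machine.

\begin{definition}[Size]
A random element $M'$ is \emph{local} if it is conditionally independent of $u$ given $X$. It has \emph{size} $b$ if, for some probability measure $\mathsf Q$, we have $\PP(M'\in\cdot\mid X)\le e^b\,\mathsf Q(\cdot)$ whenever $\|S\|_2\le S_{\max}:=4(1+l)(1+\sqrt c)^2$.
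\end{definition}

For a $B$-bit message $M$, the pair $(\omega,M)$ is local of size $B\log2$. The score of $u$ based on any local $M'$ is $-pP_u\E[Hu\mid M',u]$.

\begin{theorem}[Linearization]\label{thm:lin}
Under Assumption \ref{as}, let $M$ be any $B$-bit message. There is a local $M'$ of size $B\log2+O(p^{3/2})$ that contains $(\omega,M)$, and an $M'$-measurable projector $\hat P$ of rank at least $p-1$, such that uniformly in $M$,
\[
\E\big\|\E[Hu\mid M',u]-Au\big\|^2\to0,\qquad\text{where } A=\hat P\,\big(\E[G\mid M']\big)^{-1}\hat P .
\]
If $l<\sqrt c$ and $p\ll B\ll p^2$, one can take $\hat P=I$ and size $(1+o(1))B\log2$, and the expectation is $o(B/p^2)$.
\end{theorem}

The proof uses two known devices. The first is the Hubbard--Stratonovich decomposition of a quadratic Gibbs measure, as in \citet{bb2019}. The second is pinning, that is, revealing a few extra samples so that one more has little effect \citep{montanari2008,rt2012}. The view of $\E[G\mid M',u]$ as an approximate Stein kernel was suggested by \citet{lnp2015}.

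\subsection{Many Machines: The Efficiency Gap}

Define
\[
\cE(\beta)=\frac1\vartheta\Big\{\max_{\nu\in\cN_\beta}\int\frac{d\nu(x)}x-1\Big\}.
\]

\begin{proposition}[Shape of the efficiency curve]\label{prop:shape}
We have $\cE(0)=(1-c/l^2)_+$ and $\cE(0)<\cE(\beta)<1$ for $0<\beta<\infty$. Moreover $\cE(\beta)\to1$ as $\beta\to\infty$.
\end{proposition}

When $l<\sqrt c$ we have $\bar x=1$ and $\cE(0)=0$, so subquadratic budgets call for a finer constant. Let $[x_-,x_+]$ be the convex hull of the support of $\mu$, and set
\begin{equation}\label{kappa}
D_1(m)=\frac12\sup_s\int\log\{1+s(m-x)\}\,d\mu(x),\qquad
\kappa=\sup_{m>0,\ m\ne1}\frac{(m-1)^2}{m\,D_1(m)} .
\end{equation}
The first supremum is over real $s$ with $1+s(m-x)>0$ on $[x_-,x_+]$. The function $D_1$ is the rate function behind rank-one spherical integrals \citep{gm2005}. It is finite exactly on $(x_-,x_+)$. Expanding the logarithm gives $D_1(m)\gtrsim(m-1)^2$, and $D_1(m)\sim(m-1)^2/\{4\operatorname{Var}(\mu)\}$ as $m\to1$. Hence $4\operatorname{Var}(\mu)\le\kappa<\infty$.

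\begin{theorem}[Exact one-round minimax risk]\label{thm:many}
Under Assumption \ref{as} and \eqref{budget}, put
\[
e_p=\begin{cases}\cE(\beta),&\text{if }\beta>0\text{ or }l>\sqrt c,\\[2pt]
\kappa B\log2/(\vartheta p^2),&\text{if }\beta=0\text{ and }l<\sqrt c.\end{cases}
\]
Then $R(K,B)\to0$ if and only if $Ke_p\to\infty$, and in that case
\[
R(K,B)=\frac{2+o(1)}{K\vartheta\,e_p}.
\]
Algorithm \ref{alg} approaches this risk. In the first case, the entries of $A_0$ are the reciprocals of the quantiles of a nearly optimal $\nu$. In the second, about $B\log2/\{pD_1(m)\}$ entries equal $1/m$, for a nearly optimal $m$, and the rest equal $1$.
\end{theorem}

Thus one round is enough for consistency below the local threshold, provided $KB\gg p^2$. Above the threshold, all budgets with $p\ll B\ll p^2$ are equivalent. This last conclusion extends to several spikes and to fixed $K$.

\begin{corollary}[Optimality of divide-and-conquer]\label{cor}
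Let $\Sigma=I+\sum_{i\le r}l_iu_iu_i\T$, where $U=(u_1,\dots,u_r)$ has orthonormal columns and $l_1>\dots>l_r>\sqrt c$ are fixed. Suppose $p\ll B\ll p^2$. For any $K$, every one-round estimator $\hat U$ with $r$ orthonormal columns satisfies
\[
\sup_U\E\|\hat U\hat U\T-UU\T\|_F^2\ge(2-o(1))\sum_{i\le r}\Big\{1+K\frac{l_i^2-c}{c(1+l_i)}\Big\}^{-1}.
\]
For each fixed $K$, the estimator of \citet{fan2019} with quantized eigenvectors attains this bound.
\end{corollary}

So the variance inflation in Theorem 1 of \citet{li2025} cannot be reduced by any subquadratic one-round protocol.

\subsection{Two Machines: The Phase Transition Gap}

Now let a single machine send $B$ bits to a center that holds $n_0$ further observations, with $p/n_0\to c_0\in(0,\infty)$. Let $R_0(B)$ be the minimax risk. Define
\[
\theta_0=\frac{l^2}{c_0},\qquad \varsigma(q)=\frac{\theta_0q}{1+lq},\qquad
f_\nu(s)=1-\int\frac{x}{1+sx}\,d\nu(x).
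\]

\begin{theorem}[Phase transition under a bit budget]\label{thm:two}
Under Assumption \ref{as} and \eqref{budget}, $R_0(B)\to2(1-q_*)$, where $q_*$ is the largest solution in $[0,1]$ of
\[
q=\max_{\nu\in\cN_\beta}f_\nu(\varsigma(q)).
\]
If $l<\sqrt c$, then $q_*>0$ if and only if
\begin{equation}\label{thr}
\frac{l^2}{c_0}\,\max_{\nu\in\cN_\beta}\int x^2\,d\nu(x)>1 .
\end{equation}
\end{theorem}

At $\beta=0$ the maximum in \eqref{thr} is $1$, and the condition is the center's own threshold $l^2>c_0$. As $\beta\to\infty$ the maximum tends to $\int x^2d\mu=c/(c-l^2)$, a value obtained by differentiating $\bar x=1$ in $l$. The condition then becomes the pooled threshold $l^2/c+l^2/c_0>1$. For a given $\nu$, the fixed-point equation has the form known from Bayesian low-rank estimation \citep{miolane2018}. The new content is that the optimization over all messages reduces to one over $\cN_\beta$.

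\section{Discussion}

Both gaps of one-round distributed PCA are governed by the set $\cN_\beta$. The efficiency is determined by its largest inverse moment, and the recovery threshold by its largest second moment.

The optimal codebooks have exponential size, so our results are benchmarks for practical quantizers. Finding fast codes that approach them is a natural next step. We have not treated budgets $B=O(p)$, the critical spike $l=\sqrt c$, or several spikes at quadratic budgets. Nor do we obtain the exact risk when a fixed number $K\ge2$ of machines all send quadratic messages, since they may then gain by coordinating their codebooks.

\appendix

\section{Proof of Theoretical Results}

Throughout, $u$ is uniform on the sphere. This suffices for lower bounds. Our protocols are rotation equivariant, so their risk does not depend on $u$. External results are collected in Appendix \ref{app:useful}.

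\subsection{Preliminaries}

For large $p$, the spectrum of $G$ lies in $[1/a_+,1/a_-]$, where $a_+=2+2l/c$. Let $v$ be the leading eigenvector of $S$. Put $P=I-vv\T$ if $l>\sqrt c$, and $P=I$ otherwise. Define
\[
V=P_uHu+(1-1/p)u=Hu-\xi u,\qquad \xi=u\T Hu-1+1/p .
\]
Since $n\,u\T Su/(1+l)\sim\chi_n^2$, we have $\E\xi^2\lesssim1/p$. Now apply Proposition \ref{prop:spec}. If $l<\sqrt c$, then $GH=I$ outside an exponentially unlikely event. If $l>\sqrt c$, the eigenvalue of $H$ on $v$ tends to zero, and the others exceed $a_-$ with high probability. Hence
\begin{equation}\label{GV}
\begin{aligned}
&\E\|GV-u\|^2\lesssim1/p&&\text{if }l<\sqrt c,\\
&\E\|GV-Pu\|^2+\E(v\T V)^2\to0&&\text{if }l>\sqrt c .
\end{aligned}
\end{equation}

For smooth $\Phi:\mathbb R^p\to\mathbb R^p$, the spherical divergence of $P_u\Phi$ is $\tr(P_u\nabla\Phi)-(p-1)u\T\Phi$. So under a density proportional to $e^{\ell(u)}$ on the sphere,
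\begin{equation}\label{ibp}
\E\tr(P_u\nabla\Phi)=\E\big[\Phi\T\{(p-1)u-P_u\nabla \ell\}\big].
\end{equation}
For the posterior given $X$, the vector in braces is $pV$.

\begin{lemma}[Stein identities]\label{lem:stein}
Let $\cF$ be generated by a local random element, and let $R,F$ be $\cF$-measurable matrices with operator norms at most $C$.
\begin{enumerate}
\item[(a)] $\E[u\T RV]=\E[\tau(R)-u\T Ru/p]$.
\item[(b)] If $\E\|R\,\E[V\mid\cF,u]-Fu\|^2\to0$, then $u\T Fu-\tau(R)\to0$ in $L^2$. For every $F$, $u\T PFPu-\tau(FG)\to0$ in $L^2$.
\item[(c)] If $l<\sqrt c$ and $F$ is symmetric, then $|\E[u\T Fu-\tau(FG)]|\lesssim p^{-1/2}(\E\|Fu\|^2)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\Phi=R\T u$ in \eqref{ibp}, conditionally on $X$ and $\cF$. For (b), take $\Phi=YR\T u$ with $Y=u\T Fu-\tau(R)$. This gives $\E[Yu\T RV]=\E[Y\tau(R)]+O(1/p)$. The left side is $\E[Yu\T Fu]+o(1)$, so $\E Y^2\to0$. For the second claim in (b), add $X$ to $\cF$ and use \eqref{GV} with the pair $(PFG,PFP)$. Part (c) follows from \eqref{GV} and (a) with $R=FG$.
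\end{proof}

Taking $F=I$ in (b) and using Proposition \ref{prop:spec} gives
\begin{equation}\label{xbar}
1-\bar x=\frac{(1-c/l^2)_+}{1+c/l}.
\end{equation}
For a bounded local symmetric matrix $A$, write $L=A-I$ and define
\begin{equation}\label{Jlin}
\cJ(A)=\E[2\tau(A)-\|Au\|^2]-1=2\gamma-\E\|Lu\|^2,\qquad \gamma=\E[\tau(L)-u\T Lu].
\end{equation}
By Lemma \ref{lem:stein}(a), also $\gamma=\E[(Lu)\T P_uHu]$.

Given its eigenvalues, $S$ has Haar eigenvectors. Let $M'$ have size $b$, and let $\mathcal A\subset\{\|S\|_2\le S_{\max}\}$ be an event determined by the eigenvalues. The definition of size gives, for every measurable set $\mathcal C$,
\begin{equation}\label{union}
\PP\{(G,M')\in\mathcal C,\ \mathcal A\}\le e^b\sup_{m',\,G_0}\PP_O\{(OG_0O\T,m')\in\mathcal C\},
\end{equation}
where $O$ is Haar and $G_0$ ranges over the values of $G$ on $\mathcal A$.

\subsection{What a Message Can Say About the Resolvent}

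Call $\nu$ \emph{admissible} if $\cD(\nu)<\beta$ or $\nu=\delta_{\bar x}$. By \eqref{D}, $\cD$ is convex in $T_\nu$, and it vanishes only at $\delta_{\bar x}$. Replacing $T_\nu$ by $tT_\nu+(1-t)\bar x$ with $0<t<1$ therefore gives a law of rate at most $t\cD(\nu)$. So admissible laws are dense in $\cN_\beta$.

\begin{lemma}[Quadratic budgets]\label{lem:quad}
(a) Let $M'$ be local of size $B\log2+o(p^2)$, let $\Gamma=\E[G\mid M']$, and let $\Psi$ be convex on $(0,\infty)$. Then
\[
\E\Big(\tau(\Psi(\Gamma))-\max_{\nu\in\cN_\beta}\int\Psi\,d\nu\Big)_+\to0 .
\]
(b) Let $\nu$ be admissible and $m_i=T_\nu((i-1/2)/p)$. The minimum of $p^{-1}\sum_i|(O\T GO)_{ii}-m_i|$ over $2^{B-B_1}$ independent Haar matrices tends to zero in probability.
\end{lemma}

\begin{proof}
Let $\nu_O$ be the empirical law of the diagonal of $O\T GO$. Let $\mathcal A$ be the event that $\|S\|_2\le S_{\max}$ and that the spectral distribution of $G$ is within Wasserstein distance $\delta_p$ of $\mu$. Choose $\delta_p\to0$ so slowly that $\PP(\mathcal A)\to1$. Proposition \ref{prop:ldp} holds along every sequence of spectra converging to $\mu$, hence uniformly on $\mathcal A$.

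(a) Let $O$ be an $M'$-measurable eigenbasis of $\Gamma$. By Jensen's inequality, $\tau(\Psi(\Gamma))\le\E[\int\Psi\,d\nu_O\mid M']$. Let $\mathcal C$ be the set of laws on $[1/a_+,1/a_-]$ for which $\int\Psi\,d\nu$ exceeds the stated maximum by at least $\eps$. This set is compact and disjoint from $\cN_\beta$, so $\cD\ge\beta'$ on $\mathcal C$ for some $\beta'>\beta$. By \eqref{union},
\[
\PP(\nu_O\in\mathcal C)\le2^{-(\beta'-\beta-o(1))p^2/2}+o(1)\to0 .
\]
All the quantities are bounded, so (a) follows.

(b) For $\nu=\delta_{\bar x}$ a single matrix suffices. Otherwise, $\nu_O$ is within $\eps$ of $\nu$ with probability at least $2^{-(\cD(\nu)+o(1))p^2/2}$. By exchangeability, requiring the diagonal to be nondecreasing costs a factor of at most $p!=2^{o(p^2)}$. Since $\cD(\nu)<\beta$, the codebook contains such a matrix with probability tending to one.
\end{proof}

For the rest of this subsection, $l<\sqrt c$ and $\varphi(m)=(m-1)^2/m$. Call a symmetric matrix \emph{$\delta$-typical} if its order is in $[(1-\delta)p,p]$, its spectrum is in $[x_--\delta,x_++\delta]$, and its spectral distribution is within Wasserstein distance $\delta$ of $\mu$. By interlacing, compressing a $\delta$-typical matrix to a subspace of codimension at most $\delta'p$ gives a $C(\delta+\delta')$-typical matrix.

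\begin{lemma}[One direction]\label{lem:one}
Fix $\eps>0$ and a positive $m\ne1$. There is $\delta>0$ such that the following holds for large $p$ and every $\delta$-typical $G'$. For a uniform unit vector $o$, let $\pi$ be the probability that $o\T G'o\ge m$ if $m>1$, or that $o\T G'o\le m$ if $m<1$. Then $\pi\le e^{-p(\varphi(m)/\kappa-\eps)}$. If $m\in(x_-,x_+)$, then also $\pi\ge e^{-p(D_1(m)+\eps)}$.
\end{lemma}

\begin{proof}
Take $m>1$; the other case is symmetric. Let $x_j$ be the eigenvalues of $G'$ and let $g_j$ be independent standard normal. Then $\pi=\PP\{\sum_jg_j^2(x_j-m)\ge0\}$. Chernoff's bound gives $\pi\le\prod_j\{1+s(m-x_j)\}^{-1/2}$ for $s\ge0$ whenever the factors are positive. Negative $s$ do not contribute to $D_1(m)$, and $D_1(m)\ge\varphi(m)/\kappa$. This proves the upper bound.

For the lower bound, minimize $\frac12\int(w-1-\log w)\,d\mu$ over positive continuous $w$ with $\int w(x)(x-m)\,d\mu>0$. This convex problem is strictly feasible because $m<x_+$. Its Lagrange dual is the supremum defining $D_1(m)$, so its value is $D_1(m)$. Fix a nearly optimal $w$ and change the law of $g_j$ to $N(0,w(x_j))$. For small $\delta$, the event then has probability tending to one, and the relative entropy is at most $p(D_1(m)+\eps/2)$. The data processing inequality gives the bound.
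\end{proof}

For $A$ with spectrum in $[a_-,a_+]$, put $N=I-A^2$, $\Delta=G-\tau(G)I$, and
\[
W(A,G)=\tr(N\Delta)-\|L\|_F^2 .
\]
The next lemma needs a spherical integral bound for matrices of small Frobenius norm but possibly full rank. The case of sublinear rank is treated by \citet{hk2022}.

\begin{lemma}[Many directions]\label{lem:many}
For $0<\eps<1$ there are $\delta,\delta'>0$ such that, for large $p$, every $\delta$-typical $p\times p$ matrix $G_0$, every fixed $A$ with spectrum in $[a_-,a_+]$ and every $w\ge0$,
\[
\PP_O\{W(A,OG_0O\T)\ge w\}\le e^{-(1-\eps)pw/\kappa}+e^{-\delta'p^2}.
\]
\end{lemma}

\begin{proof}
As a function of $O$, $\tr(N\Delta)$ is centered and $C\|L\|_F$-Lipschitz. By Proposition \ref{prop:conc}(a), for some $c_1>0$,
\begin{equation}\label{crude}
\PP_O(W\ge w)\le\exp\{-c_1p(w+\|L\|_F^2)\}.
\end{equation}
This settles the case $\|L\|_F^2>\delta p$. When $\|L\|_F^2\le\delta p$ and $\delta$ is small, we claim that
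\begin{equation}\label{mgf}
\log\E_O\exp\{(p/\kappa)\tr(N\Delta)\}\le(1/\kappa+c_1\eps)\,p\|L\|_F^2 .
\end{equation}
Then $\PP_O(W\ge w)\le\exp(-pw/\kappa+c_1\eps p\|L\|_F^2)$. The geometric mean of this bound and \eqref{crude}, with weights $1-\eps$ and $\eps$, proves the lemma.

To prove \eqref{mgf}, write $\tr(N\Delta)=\sum_i(1-a_i^2)\,o_i\T\Delta_0o_i$. Here $a_i$ are the eigenvalues of $A$, $o_i$ are the columns of a Haar matrix, and $\Delta_0=G_0-\tau(G_0)I$. Fix $0<\eta<1$. Call $i$ large if $|a_i-1|>\eta$, and small otherwise. There are $r\le\|L\|_F^2/\eta^2\le\delta p/\eta^2$ large indices.

\emph{Small indices.} Condition on the large columns and let $p'=p-r$. Write the compression of $\Delta_0$ to their orthogonal complement as $\Delta^\circ+tI$, with $\tr\Delta^\circ=0$. Then $|t|\lesssim r/p$, so $t$ contributes at most $C(r/p)\sqrt p\,\|L\|_F\le C\sqrt\delta\,r$ to the sum. The remaining contribution is $f=\tr(\Theta D)$, where $\Theta=\diag(1-a_i^2:i\text{ small})$ and $D$ is a Haar conjugate of $\Delta^\circ$.

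Let $\psi(s)=\log\E e^{sf}$, and let $\E_s$ denote expectation under the tilt by $e^{sf}$. Use the Laplacian on $SO(p')$ built from the generators $e_ie_j\T-e_je_i\T$, $i<j$. It maps $f$ to $-2p'f$, and $\|\nabla f\|^2=2Y$ with $Y=\|\Theta D-D\Theta\|_F^2$. Integration by parts gives
\[
\psi'(s)=\frac s{p'}\,\E_sY .
\]
Letting $s\to0$, and applying Schur orthogonality on traceless symmetric matrices,
\[
\E_0Y=p'\,\E_0f^2\le\frac{2p'\|\Theta\|_F^2\|\Delta^\circ\|_F^2}{(p'-1)(p'+2)}\le\frac2{p'}\|\Theta\|_F^2\|\Delta^\circ\|_F^2 .
\]
Since $Y\lesssim\|\Theta\|_F^2$, the tilted law has relative entropy at most $s\psi'(s)\lesssim p\|\Theta\|_F^2$ for $0\le s\le p/\kappa$. Also $Y$ is $C\eta\|\Theta\|_F$-Lipschitz. Proposition \ref{prop:conc}(a) gives $\E_sY\le\E_0Y+C\eta\|\Theta\|_F^2$. Integrating in $s$, and taking $\delta$ small given $\eta$,
\[
\psi(p/\kappa)\le\frac p{\kappa^2}\{\operatorname{Var}(\mu)+C\eta\}\|\Theta\|_F^2\le p\Big(\frac1\kappa+C\eta\Big)\sum_{i\text{ small}}(a_i-1)^2 .
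\]
The last step uses $|1-a_i^2|\le(2+\eta)|a_i-1|$ and $\kappa\ge4\operatorname{Var}(\mu)$.

\emph{Large indices.} Reveal the large columns one at a time. Each is uniform on the orthogonal complement of its predecessors. For $a,m>0$,
\[
(1-a^2)(m-1)-\varphi(m)=1+a^2-a^2m-1/m\le(1-a)^2 .
\]
Apply the upper bound in Lemma \ref{lem:one} on a fine finite grid of values of $m$. For any $\eps'>0$ and small $\delta$, the conditional expectation of $\exp\{(p/\kappa)(1-a_i^2)o_i\T\Delta_0o_i\}$ is then at most $\exp\{p((a_i-1)^2/\kappa+\eps')\}$.

Altogether, the left side of \eqref{mgf} is at most $p\|L\|_F^2\{1/\kappa+C\eta+(\eps'+C\sqrt\delta)/\eta^2\}$. Choose $\eta$, then $\eps'$, then $\delta$ small.
\end{proof}

\begin{lemma}[Subquadratic budgets]\label{lem:sub}
(a) Let $A$ be local with spectrum in $[a_-,a_+]$, and put $\lambda^2=\E\tau(L^2)$. Then $|\cJ(A)-\E W(A,G)/p|\lesssim\lambda p^{-1/2}+1/p$.

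(b) Let $M'$ be local of size $b$, with $p\ll b\ll p^2$, and let $\Gamma=\E[G\mid M']$. Then $\cJ(\Gamma^{-1})\le(\kappa+o(1))\,b/p^2$ and $\E\|\Gamma-I\|_F^2\lesssim b/p$.
\end{lemma}

\begin{proof}
(a) Lemma \ref{lem:stein}(c) with $F=(\tau(G)-1)I$ gives $\E(\tau(G)-1)^2\lesssim1/p$. With $F=L^2$ it gives $\E\|Lu\|^2\lesssim\lambda^2+1/p$. Now
\[
\cJ(A)-\E W/p=\E[u\T Nu-\tau(NG)]+\E[\tau(N)(\tau(G)-1)].
\]
Since $N=-(A+I)L$, Lemma \ref{lem:stein}(c) bounds the first term and the Cauchy--Schwarz inequality bounds the second.

(b) Put $A=\Gamma^{-1}$. Outside an exponentially unlikely event, $G$ is $\delta$-typical and $\|S\|_2\le S_{\max}$. Take $w=\kappa(b+p)/\{(1-\eps)p\}$. By \eqref{union} and Lemma \ref{lem:many}, $\PP(W\ge w)$ is exponentially small in $p$. As $|W|\lesssim p$ and $\eps$ is arbitrary, $\E W\le(\kappa+o(1))b/p$. Conditioning on $M'$ also gives
\[
\E W/p=\E\tau(L^2\Gamma)+O(\lambda p^{-1/2})\ge\lambda^2/a_+-C\lambda p^{-1/2}.
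\]
Hence $\lambda^2\lesssim b/p^2$. This gives the second claim, and (a) then gives the first.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}

We construct a variable $y$ that separates $u$ from the data. We then append copies of $y$ to the message until $y$ itself says almost nothing new about $G$.

\emph{Step 1: the auxiliary variable.} Let $\alpha=nl/(1+l)$. Given $(X,u)$, draw
\[
y\sim N\big(\alpha(S+I)u,\ \alpha(S+I)\big).
\]
In the joint density of $(u,X,y)$, the terms quadratic in $u$ cancel up to a constant, and $u$ appears only through $e^{y\T u}$. So given $y$, the vector $u$ has density proportional to $e^{y\T u}$ and is independent of $X$. Put $V'=(p-1)u-P_uy$. Since $\alpha P_uSu=-pP_uHu$,
\begin{equation}\label{Vp}
\E[V'\mid X,u]=pV .
\end{equation}
For a fixed unit vector $e$, apply \eqref{ibp} conditionally on $y$ with $\Phi=ee\T V'$. This gives
\begin{equation}\label{vmf}
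\E[(e\T V')^2\mid y]=\E\big[(p-1+u\T y)\|P_ue\|^2+(e\T u)\,y\T P_ue\,\big|\,y\big]\le p+2\|y\|.
\end{equation}
When $\|S\|_2\le S_{\max}$, the density of $y$ given $(X,u)$ is at most $e^{Cp}$ times that of $N(0,2\alpha(S_{\max}+1)I)$. So a fresh draw from the law of $y$ given $X$ is local of size $Cp$.

\emph{Step 2: pinning.} If $l>\sqrt c$, let $\hat v$ be the point closest to $v$ in a fixed $(1/p)$-net of the sphere with at most $(3p)^p$ points, and let $\hat P=I-\hat v\hat v\T$. Otherwise omit $\hat v$ and let $\hat P=I$. Let $y^1,y^2,\dots$ be draws from the law of $y$ given $X$, conditionally independent of each other and of everything else. Put
\[
M^j=(\omega,M,\hat v,y^1,\dots,y^j),\qquad\Gamma_j=\E[G\mid M^j].
\]
The size of $M^j$ is $B\log2+Cjp$, plus $O(p\log p)$ if $\hat v$ is present. The $\Gamma_j$ form a martingale. So for every $j_0$ there is $j<j_0$ with
\[
\delta:=\E\|\Gamma_{j+1}-\Gamma_j\|_F^2\le\E\|\Gamma_{j_0}-I\|_F^2/j_0 .
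\]
Set $M'=M^j$ and $\Gamma=\Gamma_j$. In general take $j_0=\lceil\sqrt p\,\rceil$, so that $\delta\lesssim\sqrt p$. If $l<\sqrt c$ and $p\ll B\ll p^2$, take $j_0=\lceil\sqrt{B/p}\,\rceil$ instead, so that $\delta\lesssim\sqrt{B/p}$ by Lemma \ref{lem:sub}(b). In both cases the size is as stated.

\emph{Step 3: the key inequality.} Let $Z=\E[G-\Gamma\mid M',y]$. The triple $(X,M',y)$ has the same law as $(X,M',y^{j+1})$, so $\E\|Z\|_F^2=\delta$. Given $y$, the vector $u$ is independent of $(X,M')$, so also $Z=\E[G-\Gamma\mid M',y,u]$. By \eqref{Vp},
\[
p\,\E[(G-\Gamma)V\mid M',u]=\E[(G-\Gamma)V'\mid M',u]=\E[ZV'\mid M',u].
\]
Jensen's inequality and \eqref{vmf} now give
\begin{equation}\label{key}
\E\big\|\E[(G-\Gamma)V\mid M',u]\big\|^2\le p^{-2}\,\E\big[(p+2\|y\|)\|Z\|_F^2\big]\lesssim\frac{\delta+1}p .
\end{equation}
Here we used that $\|Z\|_F^2\lesssim p$ and that $\E[\|y\|;\|y\|>Cp]$ is exponentially small for large $C$.

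\emph{Step 4: conclusion.} Write
\[
\E[V\mid M',u]=\Gamma^{-1}\E[GV\mid M',u]-\Gamma^{-1}\E[(G-\Gamma)V\mid M',u].
\]
If $l<\sqrt c$, then \eqref{GV} and \eqref{key} give $\E\|\E[V\mid M',u]-\Gamma^{-1}u\|^2\lesssim(\delta+1)/p$. If $l>\sqrt c$, they give $\E[V\mid M',u]=\Gamma^{-1}\hat Pu+o(1)$ in $L^2$. Since $\hat v\T V\to0$ in $L^2$, multiplying the left side by $\hat P$ changes it by $o(1)$. Finally, $\E\|Hu-V\|^2\lesssim1/p$. This proves the theorem, with either $Hu$ or $V$ in the statement. \qed

\subsection{Proof of Theorem \ref{thm:many}}

For a local $M'$, let $J(M')=\E\|\E[P_uHu\mid M',u]\|^2$. Up to the factor $p^2$, this is the average trace of its Fisher information. By Jensen's inequality, it does not decrease when $M'$ is enlarged. As in \citet{barnes2020}, we pass from information to risk by a van Trees argument.

\begin{lemma}[Information bound]\label{lem:vt}
Let $Q$ be a function of $(\omega,M_1,\dots,M_K)$ with $0\preceq Q\preceq I$ and $\tr Q\le r$, for fixed $r$. If $J(\omega,M_k)\le J$ for all $k$, then $1-\E[u\T Qu]\ge(1-o(1))/(1+KJ)$.
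\end{lemma}

\begin{proof}
Let $q=\E[u\T Qu]$ and $z_k=\E[P_uH_ku\mid\omega,M_k,u]$. The tangent field $\Phi=P_uQu$ has divergence $\tr Q-p\,u\T Qu$, and $\E\|\Phi\|^2\le q(1-q)$. Given $(u,\omega)$, the machines are independent and the $z_k$ are centered. Applying \eqref{ibp} to the posterior given all the data,
\[
\E[\tr Q]/p-q=\E\Big[\Phi\T\sum_kP_uH_ku\Big]=\E\Big[\Phi\T\sum_kz_k\Big].
\]
Hence $(q-r/p)_+^2\le q(1-q)KJ$. If $q\ge p^{-1/2}$, this gives $(1-o(1))q\le(1-q)KJ$, which is the claim. Otherwise the claim is trivial.
\end{proof}

\begin{lemma}[Aggregation]\label{lem:agg}
Given $u$, let $A_1,\dots,A_K$ be independent copies of a symmetric matrix $A$ with $\|A\|_2\le C$. Suppose that replacing $u$ by $Ou$ conjugates the law of $A$ by $O$. If $\E\tau(L^2)\lesssim\cJ(A)$ and $K\cJ(A)\to\infty$, then the bottom eigenvector $\hat u$ of $\sum_kA_k$ has risk at most $(2+o(1))/\{K\cJ(A)\}$.
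\end{lemma}

\begin{proof}
Fix $u$ and let $\sigma^2=\E\|Lu\|^2$. By \eqref{Jlin}, we have $\sigma^2\le2\gamma$, $\cJ\le2\gamma$ and $\cJ\le\gamma^2/\sigma^2$. By symmetry, $\E L$ is a multiple of $I$ minus $\{p/(p-1)\}\gamma\,uu\T$. Let $E=K^{-1}\sum_kL_k-\E L$. We first show that
\begin{equation}\label{four}
\E\|E\|_2^4\lesssim(\gamma/K)^2 .
\end{equation}

Write $L_k=(L_k-P_uL_kP_u)+t_kP_u+D_k$, with $D_k$ traceless on $u^\perp$. The first two terms are linear in the vector $L_ku$ and the scalar $t_k$. These are bounded and have second moments $O(\gamma)$. Their centered sums therefore have fourth moments $O((K\gamma)^2+K\gamma)$.

Given their spectra, the $D_k$ are independent Haar conjugates on $u^\perp$. Fix a unit vector $x\perp u$ and let $g$ be standard normal on $u^\perp$. By Jensen's inequality in the radial variable, for $|s|\le p/C$,
\[
\E e^{s\,x\T D_kx}\le\E e^{s\,g\T D_kg/(p-1)}\le e^{Cs^2\|D_k\|_F^2/p^2}.
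\]
Chernoff's bound and a $1/4$-net give, with conditional probability at least $1-2e^{-t}$,
\[
\Big\|\sum_kD_k\Big\|_2\lesssim\Big\{(1+t/p)\sum_k\tau(L_k^2)\Big\}^{1/2}+1+t/p .
\]
The fourth moment of this norm is thus $O((K\gamma)^2+K\gamma+1)$, which proves \eqref{four}.

Now fix a small $\eps>0$. On the event $\|E\|_2\le\eps\gamma$, projecting the eigenvector equation onto $u^\perp$ gives $\|P_u\hat u\|\le\|P_uEu\|/\{(1-2\eps)\gamma\}$. Since $\E\|P_uEu\|^2\le\sigma^2/K$, \eqref{four} yields
\[
\E\|P_u\hat u\|^2\le\frac1{(1-2\eps)^2K\cJ}+\frac C{\eps^4(K\cJ)^2}.
\]
The loss equals $2\|P_u\hat u\|^2$, and $\eps$ is arbitrary.
\end{proof}

\emph{Lower bound.} Let $M$ be any message, and take $M'$, $\Gamma$ and $A$ from Theorem \ref{thm:lin}. Suppose first that $\beta>0$ or $l>\sqrt c$, so that $e_p>0$ by Proposition \ref{prop:shape}. Theorem \ref{thm:lin} and Lemma \ref{lem:stein}(a) give
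\[
J(M')=\E\|\E[V\mid M',u]\|^2-(1-1/p)^2=\E[u\T AV]-1+o(1)=\E\tau(\Gamma^{-1})-1+o(1).
\]
By Lemma \ref{lem:quad}(a) with $\Psi(x)=1/x$, this is at most $\vartheta\cE(\beta)+o(1)$.

If $\beta=0$ and $l<\sqrt c$, let $z=\E[P_uHu\mid M',u]$. Then $z-Lu=\E[V\mid M',u]-Au+u/p$. By \eqref{Jlin}, Theorem \ref{thm:lin} and Lemma \ref{lem:sub}(b),
\[
J(M')=\cJ(A)+\E\|z-Lu\|^2\le(\kappa+o(1))B\log2/p^2 .
\]
In both cases $J(\omega,M)\le(1+o(1))\vartheta e_p$, uniformly in $M$. Lemma \ref{lem:vt} with $Q=\hat u\hat u\T$ gives
\[
R(K,B)\ge\frac{2-o(1)}{1+K\vartheta e_p}.
\]
In particular, $Ke_p\to\infty$ is necessary for consistency.

\emph{Upper bound.} Suppose first that $\beta>0$ or $l>\sqrt c$. Take an admissible $\nu$ that is nearly optimal for $\cE(\beta)$, and run Algorithm \ref{alg} with $A_0=\diag(1/m_i)$, where $m_i$ is as in Lemma \ref{lem:quad}(b). Let $A'=OA_0O\T$ be the selected codeword and $A=\hat PA'\hat P$. Since $B_1/p\to\infty$ when $l>\sqrt c$, we have $\|\hat P-P\|_2\to0$ in probability. By Lemma \ref{lem:stein}(b),
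\[
\E\|Au\|^2\le\E\|A'\hat Pu\|^2=\E\tau(A'^2G)+o(1).
\]
The encoder minimizes $\tau(A'^2G)$, so by Lemma \ref{lem:quad}(b) this is at most $\int x^{-1}d\nu+o(1)$. Also $\tau(A)\to\int x^{-1}d\nu$. Hence $\cJ(A)\ge\int x^{-1}d\nu-1-o(1)$, and Lemma \ref{lem:agg} applies.

If $\beta=0$ and $l<\sqrt c$, fix $m\in(x_-,x_+)\setminus\{1\}$ nearly optimal in \eqref{kappa}. Let $A_0$ have $r=\lfloor B\log2/\{p(D_1(m)+2\eps)\}\rfloor$ leading entries equal to $1/m$, and the rest equal to $1$. Then $1\ll r\ll p$. Apply Lemma \ref{lem:one} successively to the first $r$ columns of a Haar matrix. For typical $G$, all of them satisfy the event in that lemma with probability at least $e^{-pr(D_1(m)+\eps)}$. So the codebook contains such a matrix with probability tending to one. For this codeword,
\[
W\ge r\{(1-m^{-2})(m-\tau(G))-(1-1/m)^2\}=r\{\varphi(m)+o_p(1)\}.
\]
The encoder maximizes $W$, and always $|W|\lesssim r$. Lemma \ref{lem:sub}(a) gives $\cJ(A)\ge(\varphi(m)-o(1))r/p$, while $\tau(L^2)\lesssim r/p$. Lemma \ref{lem:agg} applies again.

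Letting $\eps\to0$, and letting $\nu$ or $m$ approach the optimum, completes the proof. \qed

\subsection{Proof of Proposition \ref{prop:shape}}

Since $\cN_0=\{\delta_{\bar x}\}$, the value of $\cE(0)$ follows from \eqref{xbar}. The Marchenko--Pastur law has mean one, so $\int x^{-1}d\mu=1+\vartheta$.

An operator-norm ball of radius $\eps$ in the orthogonal group has Haar measure at least $e^{-C_\eps p^2}$. By Proposition \ref{prop:ldp}, laws of finite rate therefore come arbitrarily close to $\mu$. This gives $\cE(\beta)\to1$. Shrinking one of these laws toward $\bar x$ gives a nondegenerate member of $\cN_\beta$ for any $\beta>0$. So $\cE(\beta)>\cE(0)$ by Jensen's inequality.

Every $\nu\in\cN_\beta$ is dominated by $\mu$ in the convex order, and $1/x$ is strictly convex. To prove $\cE(\beta)<1$, it thus suffices to show that $\cD(\mu)=\infty$. Take deterministic bounded $G_0$ with spectral distribution tending to $\mu$. For some $0<\delta<1/2$, it has two spectral subspaces of dimension at least $2\delta p$ whose eigenvalues are $\delta$ apart. Suppose that the empirical law of $d_i=o_i\T G_0o_i$ is within $\eps$ of $\mu$. Then
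\[
\sum_i\|G_0o_i-d_io_i\|^2=\tr G_0^2-\sum_id_i^2\le C\eps p .
\]
So at least half of the columns have squared projection at most $C\eps$ on one of the two subspaces. Given at most $\delta p$ other columns, a Haar column has this property with probability at most $2(C\eps)^{\delta p/2}$. A union bound over sets of $\lfloor\delta p\rfloor$ columns bounds the total probability by $4^p(C\eps)^{\delta p\lfloor\delta p\rfloor/2}$. Letting $\eps\to0$ gives $\cD(\mu)=\infty$. \qed

\subsection{Proof of Corollary \ref{cor}}

Let $U$ be uniform. The loss is $2\sum_i(1-u_i\T\hat U\hat U\T u_i)$. Fix $i$ and treat $(u_j)_{j\ne i}$ as public randomness. The coordinates of the data along these vectors are independent of the rest and of $u_i$, so they act as private randomness. What remains is Assumption \ref{as} in dimension $p-r+1$ with spike $l_i$. The proof of Theorem \ref{thm:many} gives $J\le(l_i^2-c)/\{c(1+l_i)\}+o(1)$. Apply Lemma \ref{lem:vt} to the compression of $\hat U\hat U\T$ and sum over $i$.

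The computation for fixed $K$ is essentially that of \citet{baharav2025}. Put $q_i=(1-c/l_i^2)/(1+c/l_i)$. With suitable signs, the local eigenvectors satisfy $v_{ki}\T u_j\to\sqrt{q_i}\,1_{i=j}$ \citep{paul2007}. Their components orthogonal to $U$ are rotation invariant and independent across machines. So the Gram matrix of the $v_{ki}$ tends to $\bigoplus_i\{(1-q_i)I_K+q_i\mathbf 1\mathbf 1\T\}$. The estimator is then asymptotically the span of the sums $\sum_kv_{ki}$, and
\[
1-u_i\T\hat U\hat U\T u_i\to\{1+Kq_i/(1-q_i)\}^{-1}.
\]
This matches the bound. Quantization with $B\gg p$ bits changes each eigenvector by $o(1)$. \qed

\subsection{Proof of Theorem \ref{thm:two}}

Let $F(s)=\max_{\nu\in\cN_\beta}f_\nu(s)$. Each $f_\nu$ is nonnegative, increasing and concave on $[0,\infty)$. So $F(\varsigma(q))/q$ is continuous and strictly decreasing on $(0,1]$, and it is less than $1$ at $q=1$. By \eqref{xbar}, its limit at $0$ is infinite if $l>\sqrt c$, and equals the left side of \eqref{thr} if $l<\sqrt c$. This proves the last assertion of the theorem. It also shows that $F(\varsigma(q))-q$ has the sign of $q_*-q$ on $(0,1]$.

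Write the center's data as $X_0=Z\Sigma^{1/2}$, with $Z$ standard Gaussian. Let $H_0$ be the matrix \eqref{H} for this sample. Both bounds come from the following inequality.

\begin{lemma}\label{lem:gordon}
Fix $s>0$. Let $0\preceq A\preceq a_+I$, with $(A,u)$ independent of $Z$. Put $q_s=1-\tau((A+sI)^{-1})$ and suppose that
\begin{equation}\label{nish}
s\,u\T(A+sI)^{-1}u=q_s+o_p(1).
\end{equation}
Then the matrix $T=A+H_0-I$ satisfies
\[
T\succeq\{s-\varsigma(q_s)\}\big(uu\T/q_s-I\big)-o_p(1)I .
\]
\end{lemma}

\begin{proof}
By \eqref{nish}, $q_s$ is bounded away from zero with high probability. For small $\eta>0$, put
\[
w=\frac l{c_0(1+lq_s)}+\eta,\qquad\Lambda=A+sI-(1-\eta)\frac s{q_s}uu\T .
\]
By \eqref{nish}, with high probability $\Lambda\succeq(\eta s/2)I$, and then $\tr(\Sigma\Lambda^{-1})=p(1-q_s)+O(1)$. Condition on such $(A,u)$ and let $\mathcal X=\{x:x\T(\Lambda+w\Sigma)x\le1\}$. Proposition \ref{prop:conc}(b) and the Cauchy--Schwarz inequality give
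\[
\E\max_{x\in\mathcal X}\|X_0x\|\le\E\max_{x\in\mathcal X}\big\{\|g'\|\,\|\Sigma^{1/2}x\|+g\T\Sigma^{1/2}x\big\}\le\big\{n_0/w+\tr(\Sigma\Lambda^{-1})\big\}^{1/2}.
\]
The last expression in braces is at most $p\{(1+l)/l-\eta/C+o(1)\}$. The maximum on the left is $w^{-1/2}$-Lipschitz in $Z$. By Gaussian concentration, with high probability,
\[
\frac l{p(1+l)}X_0\T X_0\preceq\Lambda+w\Sigma .
\]
Therefore $T\succeq(l/c_0-s-w-o(1))I+\{(1-\eta)s/q_s-lw\}uu\T$. Since $l/c_0-w=\varsigma(q_s)-\eta$ and $lw=\varsigma(q_s)/q_s+l\eta$, letting $\eta\to0$ proves the lemma.
\end{proof}

\emph{Lower bound.} Fix $q\in(q_*,1)$ and let $s=\varsigma(q)$, so that $F(s)<q$. Take $M'$ and $A$ from Theorem \ref{thm:lin}. Lemma \ref{lem:stein}(b), with the pair $(A+sI)^{-1}$ and $(A+sI)^{-1}A$, gives \eqref{nish}. The function $1-x/(1+sx)$ is convex, and $A-\Gamma^{-1}$ has rank at most two. So Lemma \ref{lem:quad}(a) gives $q_s\le F(s)+o_p(1)$. Hence there is an $M'$-measurable event of probability tending to one on which $0<q_s\le q$ and $\rho:=s-\varsigma(q_s)$ is bounded below by a positive constant. Let $\iota$ be its indicator.

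Let $(\lambda,t)$ be the leading eigenpair of $\E[uu\T\mid M',X_0]$. Every estimator satisfies $\E(\hat u\T u)^2\le\E\lambda$. Apply \eqref{ibp} to the posterior given both samples, with $\Phi=(\iota/\rho)\,tt\T u$. This gives
\[
\E[\Phi\T(V+P_uH_0u)]=O(1/p).
\]
In $L^2$ we have $P_uH_0u=(H_0-I)u+o(1)$ and $\E[V\mid M',X_0,u]=\E[V\mid M',u]=Au+o(1)$. Consequently,
\[
o(1)=\E\big[(\iota/\rho)(t\T u)(t\T Tu)\big]=\E\big[(\iota/\rho)\,\lambda\,t\T Tt\big].
\]
By Lemma \ref{lem:gordon}, the last expression is at least
\[
\E\big[\iota\lambda\{(t\T u)^2/q-1\}\big]-o(1)=\E[\lambda^2]/q-\E\lambda-o(1).
\]
The error term in the lemma may be integrated because $\|T\|_2$ has bounded moments. Thus $(\E\lambda)^2\le q\,\E\lambda+o(1)$, and $\limsup\E\lambda\le q$. Let $q\downarrow q_*$.

\emph{Upper bound.} We may assume that $q_*>0$. Fix $q\in(0,q_*)$ and an admissible $\nu$ with $f_\nu(\varsigma(q))>q$. The machine sends the minimizer $O$ of Lemma \ref{lem:quad}(b), together with $\hat P$ from Algorithm \ref{alg}. The center forms $A=\hat PO\diag(1/m_i)O\T\hat P$ and returns the bottom eigenvector $\hat u$ of $T$.

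For every $s>0$ we have $q_s\to f_\nu(s)$. By Lemmas \ref{lem:stein}(b) and \ref{lem:quad}(b),
\[
u\T A(A+sI)^{-1}u=\frac1p\sum_i\frac{(O\T GO)_{ii}}{1+sm_i}+o_p(1)=1-f_\nu(s)+o_p(1),
\]
which is \eqref{nish}. At $s=\varsigma(q)$, the factor $s-\varsigma(q_s)$ has a negative limit. Suppose that the smallest eigenvalue of $T$ is at most $o_p(1)$. Evaluating Lemma \ref{lem:gordon} at $\hat u$ then gives $(\hat u\T u)^2\ge f_\nu(\varsigma(q))-o_p(1)\ge q-o_p(1)$. Letting $q\uparrow q_*$ finishes the proof.

It remains to bound this eigenvalue. Let $q_\nu>0$ solve $q_\nu=f_\nu(\varsigma(q_\nu))$, and put $s_\nu=\varsigma(q_\nu)<l/c_0$. Define
\[
D=\{A+(l/c_0)I\}^{-1},\qquad\zeta(s)=(l/c_0-s)^{-1}.
\]
For $0<s<l/c_0$, the matrix $D^{1/2}\Sigma D^{1/2}$ has an eigenvalue above $\zeta(s)$ exactly when $l\,u\T(A+sI)^{-1}u/\zeta(s)>1$. The left side tends to $(\theta_0-ls)f_\nu(s)/s$, which is strictly decreasing and equals $1$ at $s_\nu$. So for $s<s_\nu$, such an eigenvalue exists with high probability. By interlacing, the remaining ordered eigenvalues dominate the corresponding numbers $(1/m_i+l/c_0)^{-1}$.

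The largest sample eigenvalue is stochastically increasing in the population eigenvalues. We may therefore apply Proposition \ref{prop:by} with spike $\zeta(s)$, taking as bulk law the image of $\nu$ under $x\mapsto(1/x+l/c_0)^{-1}$. For this law,
\[
\psi(\zeta(s))=\zeta(s)+c_0\{1-f_\nu(s)\},\qquad\psi(\zeta(0))\le\psi(\zeta(s_\nu))=c_0(1+l)/l .
\]
As $\psi$ is strictly convex on $[\zeta(0),\infty)$, its derivative is positive near $\zeta(s_\nu)$. Letting $s\uparrow s_\nu$, we find that the largest eigenvalue of $D^{1/2}X_0\T X_0D^{1/2}/n_0$ is at least $c_0(1+l)/l-o_p(1)$. Since
\[
T=D^{-1}-\frac l{c_0(1+l)}\,\frac{X_0\T X_0}{n_0}+o_p(1)
\]
in operator norm, the smallest eigenvalue of $T$ is at most $o_p(1)$. \qed

\section{Some Useful Results}\label{app:useful}

\begin{proposition}[Spiked spectrum; \citealp{bs2006,paul2007}]\label{prop:spec}
Under Assumption \ref{as}, the following hold in probability. The spectral distribution of $S$ tends to the Marchenko--Pastur law, and its smallest eigenvalue is at least $(1-\sqrt c)_+^2-o(1)$. If $l<\sqrt c$, its largest eigenvalue tends to $(1+\sqrt c)^2$. If $l>\sqrt c$, its two largest eigenvalues tend to $(1+l)(1+c/l)$ and $(1+\sqrt c)^2$, and $(v\T u)^2\to(1-c/l^2)/(1+c/l)$.
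\end{proposition}

The singular values of $X/\sqrt n$ are $O(n^{-1/2})$-Lipschitz functions of a standard Gaussian matrix. So constant deviations of these eigenvalues, or of the spectral distribution of $G$, have probability exponentially small in $p$. For the same reason $\|S\|_2$ has bounded moments.

\begin{proposition}[Large deviations of the diagonal; Theorem 1.1 of \citealp{bgh2022}]\label{prop:ldp}
Let $G_p$ be deterministic symmetric matrices of bounded norm whose spectral distributions tend to $\mu$, and let $O$ be Haar orthogonal. The empirical law of the diagonal of $O\T G_pO$ satisfies a large deviation principle with speed $p^2$ and good rate function $(\log2)\cD/2$. This function vanishes only at $\delta_{\bar x}$. It is infinite unless $\nu$ is dominated by $\mu$ in the convex order.
\end{proposition}

\begin{proposition}[Generalized spikes; Theorem 4.1 of \citealp{by2012}]\label{prop:by}
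Consider $n_0$ centered Gaussian observations, with $p/n_0\to c_0$. Suppose that the population covariance has one eigenvalue $\zeta$, and that the others lie in the compact support of a law $\mathcal H$, to which their empirical distribution converges. Suppose that $\zeta$ lies to the right of this support, and put $\psi(\zeta)=\zeta+c_0\zeta\int t(\zeta-t)^{-1}d\mathcal H(t)$. If $\psi'(\zeta)>0$, the largest sample eigenvalue tends to $\psi(\zeta)$ in probability.
\end{proposition}

\begin{proposition}[Concentration and comparison]\label{prop:conc}
(a) \citep{meckes2019} If $f$ is $a$-Lipschitz on $SO(p)$ in the Frobenius norm, then $\log\E e^{t(f-\E f)}\le Ct^2a^2/p$ under Haar measure. By duality, under a law of relative entropy $d$, the mean of $f$ is at most $\E f+Ca\sqrt{d/p}$.

(b) (Sudakov--Fernique comparison; see \citealp{vershynin2018}.) Let $Z\in\mathbb R^{n_0\times p}$, $g'\in\mathbb R^{n_0}$ and $g\in\mathbb R^p$ be independent standard Gaussian. For bounded $\mathcal Y\subset\mathbb R^p$,
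\[
\E\sup_{y\in\mathcal Y}\|Zy\|\le\E\sup_{y\in\mathcal Y}\{\|g'\|\,\|y\|+g\T y\}.
\]
\end{proposition}

Part (b) compares the processes $x\T Zy$ and $\|y\|\,x\T g'+g\T y$, with $x$ a unit vector. The increment variance of the second exceeds that of the first by $(\|y\|-\|\tilde y\|)^2+2(1-x\T\tilde x)(\|y\|\|\tilde y\|-y\T\tilde y)\ge0$.

\begin{thebibliography}{99}
\small

\bibitem[Baharav et al.(2025)]{baharav2025}
Baharav, T. Z., Nicol, P. B., Irizarry, R. A., and Ma, R. (2025). Stacked SVD or SVD stacked? A random matrix theory perspective on data integration. arXiv:2507.22170.

\bibitem[Bai and Yao(2012)]{by2012}
Bai, Z. and Yao, J. (2012). On sample eigenvalues in a generalized spiked population model. \emph{J. Multivariate Anal.}, 106:167--177. Preprint version arXiv:0806.1141.

\bibitem[Baik and Silverstein(2006)]{bs2006}
Baik, J. and Silverstein, J. W. (2006). Eigenvalues of large sample covariance matrices of spiked population models. \emph{J. Multivariate Anal.}, 97:1382--1408.

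\bibitem[Barnes et al.(2020)]{barnes2020}
Barnes, L. P., Han, Y., and \"Ozg\"ur, A. (2020). Lower bounds for learning distributions under communication constraints via Fisher information. \emph{J. Mach. Learn. Res.}, 21.

\bibitem[Bauerschmidt and Bodineau(2019)]{bb2019}
Bauerschmidt, R. and Bodineau, T. (2019). A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.}, 276:2582--2588.

\bibitem[Belinschi et al.(2022)]{bgh2022}
Belinschi, S., Guionnet, A., and Huang, J. (2022). Large deviation principles via spherical integrals. \emph{Probab. Math. Phys.}, 3:543--625. Numbering as in arXiv:2004.07117.

\bibitem[Braverman et al.(2016)]{braverman2016}
Braverman, M., Garg, A., Ma, T., Nguyen, H. L., and Woodruff, D. P. (2016). Communication lower bounds for statistical estimation problems via a distributed data processing inequality. In \emph{STOC}.

\bibitem[Charisopoulos et al.(2021)]{chari2021}
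Charisopoulos, V., Benson, A. R., and Damle, A. (2021). Communication-efficient distributed eigenspace estimation. \emph{SIAM J. Math. Data Sci.}, 3:1067--1092.

\bibitem[Chen et al.(2022)]{chen2022}
Chen, X., Lee, J. D., Li, H., and Yang, Y. (2022). Distributed estimation for principal component analysis: An enlarged eigenspace analysis. \emph{J. Amer. Statist. Assoc.}, 117:1775--1786.

\bibitem[Duchi et al.(2014)]{duchi2014}
Duchi, J. C., Jordan, M. I., Wainwright, M. J., and Zhang, Y. (2014). Optimality guarantees for distributed statistical estimation. arXiv:1405.0782.

\bibitem[Dudeja and Hsu(2024)]{dudeja2024}
Dudeja, R. and Hsu, D. (2024). Statistical-computational trade-offs in tensor PCA and related problems via communication complexity. \emph{Ann. Statist.}, 52.

\bibitem[Fan et al.(2019)]{fan2019}
Fan, J., Wang, D., Wang, K., and Zhu, Z. (2019). Distributed estimation of principal eigenspaces. \emph{Ann. Statist.}, 47:3009--3031.

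\bibitem[Garber et al.(2017)]{garber2017}
Garber, D., Shamir, O., and Srebro, N. (2017). Communication-efficient algorithms for distributed stochastic principal component analysis. In \emph{ICML}.

\bibitem[Guionnet and Ma\"{\i}da(2005)]{gm2005}
Guionnet, A. and Ma\"{\i}da, M. (2005). A Fourier view on the $R$-transform and related asymptotics of spherical integrals. \emph{J. Funct. Anal.}, 222:435--490.

\bibitem[Guionnet and Zeitouni(2002)]{gz2002}
Guionnet, A. and Zeitouni, O. (2002). Large deviations asymptotics for spherical integrals. \emph{J. Funct. Anal.}, 188:461--515. Addendum, 216:230--241, 2004.

\bibitem[Husson and Ko(2022)]{hk2022}
Husson, J. and Ko, J. (2022). Spherical integrals of sublinear rank. arXiv preprint.

\bibitem[Ledoux et al.(2015)]{lnp2015}
Ledoux, M., Nourdin, I., and Peccati, G. (2015). Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.}, 25:256--306.

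\bibitem[Li et al.(2025)]{li2025}
Li, Z., Zhang, X., and Zhou, W. (2025). Few-round distributed principal component analysis: Closing the statistical efficiency gap by consensus. arXiv:2503.03123.

\bibitem[Maillard and Mourrat(2026)]{mm2026}
Maillard, A. and Mourrat, J.-C. (2026). Efficient computation of the asymptotics of extensive-rank HCIZ integrals. arXiv:2609.07771.

\bibitem[Meckes(2019)]{meckes2019}
Meckes, E. S. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.

\bibitem[Miolane(2018)]{miolane2018}
Miolane, L. (2018). Phase transitions in spiked matrix estimation: information-theoretic analysis. arXiv:1806.04343.

\bibitem[Montanari(2008)]{montanari2008}
Montanari, A. (2008). Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.}, 19:385--403.

\bibitem[Oohama(1998)]{oohama1998}
Oohama, Y. (1998). The rate-distortion function for the quadratic Gaussian CEO problem. \emph{IEEE Trans. Inform. Theory}, 44:1057--1070.

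\bibitem[Ordentlich and Polyanskiy(2024)]{op2024}
Ordentlich, O. and Polyanskiy, Y. (2024). Optimal quantization for matrix multiplication. arXiv:2410.13780.

\bibitem[Paul(2007)]{paul2007}
Paul, D. (2007). Asymptotics of sample eigenstructure for a large dimensional spiked covariance model. \emph{Statist. Sinica}, 17:1617--1642.

\bibitem[Raghavendra and Tan(2012)]{rt2012}
Raghavendra, P. and Tan, N. (2012). Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}.

\bibitem[Rahmani et al.(2025)]{rahmani2025}
Rahmani, M. R., Yassaee, M. H., and Aref, M. R. (2025). Fundamental limits of distributed covariance matrix estimation via a conditional strong data processing inequality. arXiv:2507.16953.

\bibitem[Vershynin(2018)]{vershynin2018}
Vershynin, R. (2018). \emph{High-Dimensional Probability}. Cambridge University Press.

\end{thebibliography}

\end{document}
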